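\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\boxi}{\mathrm{box}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}[1]{\mathbf{Pr}\!\left[#1\right]}
\newcommand{\pe}[1]{\mathbf{E}\!\left[#1\right]}

\title{Sharp constants for the representation of graphs\\ by axis parallel boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A box in $\mathbb{R}^d$ is a product of $d$ closed intervals. The \emph{boxicity}
$\boxi(G)$ is the least $d$ for which $G$ is the intersection graph of such boxes.
It is closely related to the dimension of posets.

Let $G$ have $n$ vertices and maximum degree $\Delta$. Chandran, Francis and
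Sivadasan proved that $\boxi(G)\le\lceil(\Delta+2)\ln n\rceil$. Groenland,
Montgomery, Nenadov and Sauermann recently proved an $O(\Delta\ln\Delta)$ bound for
both boxicity and poset dimension. These bounds have the right order of magnitude.
We study their leading constants.

We show that $\boxi(G)\le(\frac{3}{2\pi^2}+o(1))\Delta\ln n$ whenever
$n\ge\Delta^2$, and that this constant is best possible. We also show that the
largest dimension of a poset of maximum degree $\Delta$ is
$(\frac{12}{\pi^2}+o(1))\Delta\ln\Delta$. The same quantity bounds the boxicity of
every graph of maximum degree $\Delta$, and it is tight up to a factor of $2$. For
bipartite graphs the largest boxicity is $(\frac{6}{\pi^2}+o(1))\Delta\ln\Delta$.
\end{abstract}

\section{Introduction}

A \emph{box representation} of a graph $G$ in dimension $d$ assigns to each vertex a
product of $d$ closed intervals, so that two vertices are adjacent exactly when
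their boxes meet. Roberts \cite{Roberts} called the least possible $d$ the
\emph{boxicity} of $G$, written $\boxi(G)$. Even recognizing boxicity at most $2$ is
NP-complete \cite{Krat}, so it is useful to have bounds in terms of simple
parameters, such as the number of vertices $n$ and the maximum degree $\Delta$.

Chandran, Francis and Sivadasan \cite{CFS} used random permutations of the vertices
to construct a box representation in dimension $\lceil(\Delta+2)\ln n\rceil$. They
also showed that $\boxi(G)=O(\Delta^2)$, whatever the value of $n$ \cite{CFSdeg}.

Later progress came through posets. The \emph{dimension} $\dim(P)$ of a poset $P$ is
the least number of linear extensions whose intersection is $P$. The \emph{maximum
degree} of $P$ is that of its comparability graph. Adiga, Bhowmick and Chandran
\cite{ABC} showed that the largest boxicity and the largest dimension for a given
maximum degree agree up to a constant factor. For posets, F\"uredi and Kahn
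\cite{FK} had proved the upper bound $O(\Delta\ln^2\Delta)$, and Erd\H{o}s,
Kierstead and Trotter \cite{EKT} the lower bound $\Omega(\Delta\ln\Delta)$. Scott
and Wood \cite{SW} reduced the upper bound to $\Delta\ln^{1+o(1)}\Delta$.

The order of magnitude was settled in September 2026 by Groenland, Montgomery,
Nenadov and Sauermann \cite{GMNS}. They proved $\dim(P)\le50\Delta\ln\Delta$ for
$\Delta\ge5$. For large $\Delta$ their proof gives $(20+o(1))\Delta\ln\Delta$, for
dimension and for boxicity. Majumder and Mathew \cite{MM} then obtained
$\boxi(G)=O(d\ln\Delta)$ for $d$-degenerate graphs, improving the bound
$O(d\ln n)$ of \cite{ACM}. To our knowledge, no optimal leading constant was known
for a bound of the form $c\Delta\ln n$ or $c\Delta\ln\Delta$.

\subsection{Our Results}

Throughout, $o(1)$ refers to $\Delta\to\infty$ and is uniform in $n$.

\begin{enumerate}
\item Every graph satisfies
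\[
\boxi(G)\le\Big(\frac{3}{2\pi^2}+o(1)\Big)\Delta\ln\max\{n,\Delta^2\}.
\]
So the leading constant $1$ of \cite{CFS} drops to $3/(2\pi^2)\approx0.152$ when
$n\ge\Delta^2$, and to $3/\pi^2$ for all $n$. The displayed bound is attained for
$n=\Delta^2$ (Corollary~\ref{cor:n} and Theorem~\ref{thm:tight}).

\item The largest dimension of a poset of maximum degree at most $\Delta$ is
\[
\Big(\frac{12}{\pi^2}+o(1)\Big)\Delta\ln\Delta
\]
(Theorems~\ref{thm:deg} and~\ref{thm:tight}). This closes the gap between
\cite{EKT} and \cite{GMNS}. Here $12/\pi^2\approx1.216$.

\item Every graph satisfies $\boxi(G)\le(12/\pi^2+o(1))\Delta\ln\Delta$. Among
bipartite graphs the largest boxicity is $(6/\pi^2+o(1))\Delta\ln\Delta$
(Theorems~\ref{thm:deg} and~\ref{thm:tight}). For general graphs a factor of $2$
remains open.

\item We find the asymptotic boxicity of random bipartite graphs, and the
asymptotic dimension of random bipartite posets, over a range of densities
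(Corollary~\ref{cor:random}).
\end{enumerate}

The number $\pi^2$ enters as follows. A union bound over random permutations is
dominated by the few vertices that seldom come early. We set these vertices aside
and treat them separately at negligible cost. For the other vertices the exponent of
the failure probability improves by a factor of $\pi^2/6$. The lower bounds show
that no choice of permutations gains more.

\subsection{Definitions and Notations}

Graphs and posets are finite, and graphs are simple. We write $N(v)$ for the
neighborhood of $v$ and $N[v]=N(v)\cup\{v\}$. By $\Exp(\mu)$ we denote the
exponential distribution with mean $\mu$. Put
\[
\zeta=\frac{\pi^2}{6},\qquad
\phi(x)=-\ln(1-e^{-x})=\sum_{j\ge1}\frac{e^{-jx}}{j}\quad(x>0).
\]
The function $\phi$ is positive and decreasing, and $\int_0^\infty\phi=\zeta$.

In the proofs $\eps\in(0,1/10)$ is fixed, the degree is large in terms of $\eps$,
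and we let $\eps\to0$ at the end. Implied constants may depend on $\eps$, except in
$O(\eps)$.

\begin{defn}[Score function]
Choose $\gamma,K>0$ with $\int_0^K\phi(x+\gamma)\,dx\ge(1-\eps)\zeta$. Let
$g(x)=\phi(x+\gamma)$ for $0\le x\le K$ and $g(x)=0$ for $x>K$. Let
$\theta=\eps/\phi(\gamma)$.
\end{defn}

Since $0\le\theta g\le\eps$, we have $1-e^{-\theta g}\ge(1-\eps/2)\theta g$. The
density of $\Exp(\mu)$ is at least $e^{-K/\mu}/\mu$ on $[0,K]$. Hence, for all large
$\mu$,
\begin{equation}\label{eq:score}
\pe{1-e^{-\theta g(X)}}\ \ge\ \frac{(1-2\eps)\theta\zeta}{\mu}
\qquad\text{if }X\sim\Exp(\mu).
\end{equation}

We use four standard tools. The first three can be found in \cite{AS,JLR}, and the
last is a special case of \cite[Theorem 2.29]{JLR}.
\begin{itemize}
\item \emph{Chernoff bound.} If $Z$ is a sum of independent $[0,1]$-valued variables
and $\pe{Z}\le\mu$, then $\pp{Z\ge(1+\alpha)\mu}\le e^{-\alpha^2\mu/3}$ for
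$0<\alpha\le1$.
\item \emph{Local lemma.} Suppose each event in a finite family has probability at
most $p$ and is mutually independent of all but at most $d\ge1$ of the others. If
$4pd\le1$, then with positive probability none of them occurs.
\item \emph{Harris's inequality.} For increasing events determined by independent
bits, the probability that all occur is at least the product of their probabilities.
\item \emph{Talagrand's inequality.} Let $Z\ge0$ be an integer-valued function of
independent bits which changes by at most $1$ when one bit changes. Suppose that,
for every integer $j\ge1$, the event $Z\ge j$ can always be certified by at most $hj$
bits. Then $\pp{Z=0}\pp{Z\ge j}\le e^{-j/(4h)}$.
\end{itemize}

\subsection{Box Representation and Separating Orders}

An \emph{interval supergraph} of $G$ is given by closed intervals $I(v)$,
$v\in V(G)$, which meet for adjacent vertices. It \emph{separates} a non-edge $uv$ if
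$I(u)\cap I(v)=\emptyset$. By projecting boxes on the axes, $\boxi(G)$ is the least
number of interval supergraphs that together separate all non-edges \cite{Roberts}.

\begin{defn}[Separating orders]
Let $H$ be bipartite with sides $A$ and $B$. A linear order of $A$ \emph{separates}
a non-edge $ab$, where $a\in A$ and $b\in B$, if $a$ precedes every vertex of $N(b)$.
Let $f(H)$ be the least number of orders that together separate all such non-edges.
For $A'\subseteq A$ and $B'\subseteq B$, let $f(A',B')$ be the same quantity for the
subgraph induced by $A'\cup B'$.
\end{defn}

For an order $\sigma$ of $A$, let $\sigma(a)$ be the position of $a$, and let
$\sigma^*(b)=\min_{a\in N(b)}\sigma(a)$, with $\min\emptyset=\infty$. The \emph{dual
order} lists $B$ by decreasing $\sigma^*$, with ties broken arbitrarily.

For a graph $G$, let $H_G$ have two copies of $V(G)$ as its sides, with $a$ joined to
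$b$ if $a\in N[b]$. For a poset $P$, define $H_P$ likewise, with $a$ joined to $b$ if
$a\ge b$. In both cases the maximum degree grows by at most $1$. For a bipartite
graph $H$, let $P_H$ be the poset on $A\cup B$ whose relations are $b<a$ for the edges
$ab$. The following reductions are known; see \cite{FK,CFS,ABC,SW}.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] Exchanging the sides does not change $f$. Also, $f(A',B')$ is subadditive
under partitions of $A'$ and under partitions of $B'$.
\item[(b)] For $U\subseteq V(G)$, the non-edges of $G$ with an end in $U$ can be
separated by $f(U,V(G))$ interval supergraphs, where $f$ refers to $H_G$. In
particular, $\boxi(G)\le f(H_G)$.
\item[(c)] $\dim(P)\le\max\{1,f(H_P)\}$.
\item[(d)] $f(H)\le\dim(P_H)$ and $f(H)\le2\,\boxi(H)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) If $\sigma$ separates $ab$, then $\sigma^*(b)>\sigma(a)\ge\sigma^*(b')$ for all
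$b'\in N(a)$. So $b$ precedes $N(a)$ in the dual order. Subadditivity in $B'$ is
immediate. For $A'$, extend an order of one part by placing the other vertices last.

(b) Extend each order of $U$ to $V(G)$ in the same way, and put
$I(v)=[\sigma^*(v),\sigma(v)]$, as in \cite{CFS}. For an edge, both intervals contain
the position of its earlier end. If $u$ precedes $N[v]$, then $I(u)$ lies to the
left of $I(v)$.

(c) If $x\le y$, then $\sigma^*(x)\le\sigma^*(y)$. Thus sorting $P$ by $\sigma^*$,
with ties broken by a fixed linear extension, gives a linear extension. If $x$ and
$y$ are incomparable, some $\sigma$ has $\sigma^*(x)\le\sigma(x)<\sigma^*(y)$, and
its extension puts $x$ before $y$.

(d) A linear extension of $P_H$ which puts $a$ before $b$ also puts $a$ before
$N(b)$. Next, from an interval supergraph form two orders of $A$: by increasing right
endpoint and by decreasing left endpoint. If $I(a)$ lies to the left of $I(b)$, the
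first order separates $ab$. If it lies to the right, the second does.
\end{proof}

\section{The construction in terms of maximum degree}

We start from the method of Groenland, Montgomery, Nenadov and Sauermann
\cite{GMNS}. They choose orders on a set of colors which work for almost every small
set of colors, color the vertices using the local lemma, and order each color class
in both directions. Our changes are to allow some colors to be spoiled, and to allow
many more vertices to fail than the local lemma could exclude.

\begin{defn}[Palette]
A \emph{palette} consists of $m$ colors, $t$ \emph{forward} and $t$ \emph{backward}
linear orders of the colors, and a set of \emph{spoiled} colors. A sequence of colors
is \emph{good} if its entries are distinct and every unspoiled color $c$ satisfies
the following.
\begin{itemize}
\item If $c$ is not an entry, it precedes all entries in one of the $2t$ orders.
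\item If $c$ is an entry, it precedes all other entries in some forward order and in
some backward order.
\end{itemize}
\end{defn}

Note that deleting entries from a good sequence leaves it good.

\begin{lem}\label{lem:lift}
Let $A'\subseteq A$ be colored with unspoiled colors. If the colors on $N(b)\cap A'$
form a good sequence for every $b\in B'$, then $f(A',B')\le2t$.
\end{lem}
\begin{proof}
Fix a reference order of $A'$. For each order of the palette, sort $A'$ by color.
Break ties by the reference order in the forward orders, and by its reverse in the
backward orders. Consider a non-edge $ab$. If the color of $a$ does not occur on
$N(b)\cap A'$, the first condition gives a separating order. Otherwise it occurs on
exactly one vertex $a'$. One of the two tie-breaking rules puts $a$ before $a'$, and
the second condition gives a separating order.
\end{proof}

The next lemma will be used for all repairs. Up to its constant, it also follows
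from the theorem of \cite{MM}. The proof is that of \cite{GMNS} with unequal degrees.

\begin{lem}\label{lem:repair}
Let $D\ge2$ be an integer and let $1\le d\le D$. If $H$ has maximum degree at most
$D$, and all degrees on one side are at most $d$, then $f(H)\le64\,d\ln D$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:basic}(a), assume the degrees in $B$ are at most
$k=\lfloor d\rfloor$. Take $m=16D^4$, $t=\lceil(k+1)\ln(512D^6)\rceil$, independent
uniformly random orders, and no spoiled colors. In each order a given color precedes
$k$ given other colors with probability $1/(k+1)$. So a uniformly random sequence of
$k$ colors fails to be good with probability at most
\[
\frac{k^2}{m}+2me^{-t/(k+1)}\le\frac1{8D^2}.
\]
Fix a palette for which this probability is at most $1/(4D^2)$, and color $A$
uniformly at random. The event that the colors on $N(b)$ are not good shares
variables with at most $D^2$ other such events. The local lemma and
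Lemma~\ref{lem:lift} give $f(H)\le2t\le60\,d\ln D+2\le64\,d\ln D$.
\end{proof}

\begin{lem}\label{lem:palette}
There is $\delta=\delta(\eps)\in(0,1)$ such that, for every large $k$, some palette
with
\[
t=\left\lceil\frac{(1+\eps)\,k\ln k}{(1-3\eps)\zeta}\right\rceil
\]
has the following properties. At most a $k^{-\delta}$ fraction of its colors are
spoiled, and a uniformly random sequence of $k$ colors is good with probability at
least $1-k^{-\delta}$.
\end{lem}
\begin{proof}
Let $m=\lceil k^{2+\eps}\rceil$ and $W=(1+\eps)\ln k$. Draw independent labels
$X_i(c)\sim\Exp(k)$ for all colors $c$ and $1\le i\le2t$. The $i$th order lists the
colors by increasing $X_i$. The \emph{forward score} of $c$ is the sum of
$g(X_i(c))$ over the forward orders, and the \emph{backward score} is defined
likewise. Declare $c$ spoiled if either score is below $W$. By Markov's inequality
and \eqref{eq:score}, this has probability at most
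\[
2e^{\theta W}\exp\big(-t(1-2\eps)\theta\zeta/k\big)\le2e^{-\eps\theta W}
\le2k^{-\eps\theta}.
\]

Now fix the labels of an unspoiled color $c$, and let $S$ be a set of at most $k$
other colors. Independently for each $i$, the color $c$ precedes $S$ in the $i$th
order with probability at least $e^{-X_i(c)}$. Since $1-e^{-x}\le e^{-g(x)}$, it fails
to do so in all forward orders with probability at most $e^{-W}$. The same holds for
the backward orders, and it fails in all $2t$ orders with probability at most
$e^{-2W}$. Thus a random sequence of $k$ colors is not good with probability at most
\[
\frac{k^2}{m}+2ke^{-W}+me^{-2W}\le5k^{-\eps}.
\]
Take $\delta=\frac12\min\{\eps,\eps\theta\}$. Then
$2k^{-\eps\theta}+5k^{-\eps}\le k^{-\delta}$, and averaging gives the palette.
\end{proof}

A failure probability of $k^{-\delta}$ is too large for the local lemma, and the
failures of different vertices may be strongly correlated. To obtain independence we
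first split $A$ into parts. Such a splitting was used in \cite{FK} to reduce degrees.

\begin{lem}\label{lem:halves}
If $H$ has maximum degree at most $D$, there is a partition $A=A'\cup A''$ such that
both $f(A',B)$ and $f(A'',B)$ are at most $(1/\zeta+o(1))D\ln D$, as $D\to\infty$.
\end{lem}
\begin{proof}
Let $r=2\lceil\ln^2D\rceil$ and $k=\lceil(1+\eps)D/r\rceil$. Distribute $A$ at random
among $r$ parts. A given $b\in B$ has more than $k$ neighbors in some part with
probability at most $r\exp(-\eps^2D/(3r))$. Each such event shares variables with at
most $D^2$ others. By the local lemma we can fix a partition $A_1,\dots,A_r$ with
$|N(b)\cap A_i|\le k$ for all $b$ and $i$.

Take the palette of Lemma~\ref{lem:palette}, let $\eta=k^{-\delta/2}$, and color $A$
uniformly at random. Let $B_i$ be the set of $b\in B$ for which the colors on
$N(b)\cap A_i$ are not good. Then $\pp{b\in B_i}\le\eta^2$. Call $a\in A_i$
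\emph{bad} if its color is spoiled or it has more than $\eta D$ neighbors in $B_i$.
By Markov's inequality, $a$ is bad with probability at most $\eta^2+\eta\le\eps/2$.

Fix $b\in B$, and let $Y_i$ count the bad vertices in $N(b)\cap A_i$. Since $Y_i$
depends only on the colors in $A_i$, the variables $Y_i/k$ are independent. They lie
in $[0,1]$, and their sum has mean at most $\eps D/(2k)$. Hence
\[
\pp{Y_1+\dots+Y_r\ge\eps D}\le e^{-\eps D/(6k)}\le e^{-\eps r/12}\le\frac1{4D^7}.
\]
This event depends only on colors within distance $3$ of $b$, so it shares variables
with at most $D^7$ other such events. By the local lemma there is a coloring in which
every $b$ has at most $\eps D$ bad neighbors. Let $A^*$ be its set of bad vertices.

Let $A'=A_1\cup\dots\cup A_{r/2}$. Lemmas~\ref{lem:basic}(a), \ref{lem:lift}
and~\ref{lem:repair} give
\begin{align*}
f(A',B)&\le f(A'\cap A^*,B)+\sum_{i\le r/2}
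\Big(f(A_i\setminus A^*,B_i)+f(A_i\setminus A^*,B\setminus B_i)\Big)\\
&\le64\,\eps D\ln D+32\,r\eta D\ln D+rt.
\end{align*}
Here $r\eta\to0$ and $rt\le(1+O(\eps))D\ln D/\zeta$. The same bound holds for
$A''=A\setminus A'$.
\end{proof}

\begin{thm}\label{thm:deg}
For every graph $G$ and every poset $P$ of maximum degree at most $\Delta$,
\[
\boxi(G),\ \dim(P)\ \le\ \Big(\frac{12}{\pi^2}+o(1)\Big)\Delta\ln\Delta.
\]
If $G$ is bipartite, then $\boxi(G)\le(6/\pi^2+o(1))\Delta\ln\Delta$.
\end{thm}
\begin{proof}
For the first statement, apply Lemma~\ref{lem:halves} to $H_G$ and $H_P$ with
$D=\Delta+1$, and use Lemma~\ref{lem:basic}.

For bipartite $G$, apply Lemma~\ref{lem:halves} to $G$ itself. Add arbitrary orders
so that the two families have the same size. For each $i$, list $A'$ in its $i$th
order, followed by $A''$ in the reverse of its $i$th order. Represent $a\in A$ by its
position in this list. Represent $b\in B$ by the shortest interval containing the
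positions of its neighbors, or by the point $0$ if it has none. A non-edge $ab$
separated by either of the two orders is separated by this interval supergraph. Two
more interval supergraphs separate the pairs inside $A$ and inside $B$: represent one
side by distinct points, and the other by an interval containing all these points.
\end{proof}

\section{The construction in terms of the number of vertices}

Let $G$ have $n>\Delta$ vertices and maximum degree at most $\Delta$, and let
$k=\Delta+1$. The procedure of \cite{CFS} separates $uv$ when $u$ comes before all of
$N[v]$, or $v$ before all of $N[u]$. The procedure below does this at both ends of
the line. No edge may join the two ends, so only some vertices are eligible for the
right end, and we compensate by sampling them at a higher rate. Put
$q_v=\exp(-K|N[v]|/k)$, and note that $q_v\ge e^{-K}$.

\medskip
\noindent\textbf{TWO-ENDS}

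Input: $G$.

Output: an interval supergraph of $G$.

\noindent\textbf{begin}
\begin{enumerate}
\item For every $v$, independently draw $X(v)\sim\Exp(k)$ and $Y(v)\sim\Exp(kq_v)$.
\item Let $L=\{v:X(v)\le K\}$. Call $v$ \emph{free} if $N[v]\cap L=\emptyset$. Let $R$
be the set of free vertices $v$ with $Y(v)\le K$.
\item Put $z(v)=X(v)-K-1$ on $L$, $z(v)=K+1-Y(v)$ on $R$, and $z(v)=0$ elsewhere.
\item Let $I(v)$ be the shortest closed interval containing $z(w)$ for all
$w\in N[v]$ with $|z(w)|\ge|z(v)|$.
\end{enumerate}
\noindent\textbf{end.}
\medskip

If $vw$ is an edge and $|z(w)|\ge|z(v)|$, then $z(w)\in I(v)\cap I(w)$. So the output
is an interval supergraph. Note that $\pp{v\text{ is free}}=q_v$. The \emph{left
score} of $v$ is $g_L(v)=g(X(v))$. The \emph{right score} $g_R(v)$ is $g(Y(v))$ if $v$
is free, and $0$ otherwise.

For a non-edge $uv$, let $\nu(u,v)=\sum_{w\in N[v]}|N[w]\cap N[u]|$. This is
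symmetric in $u$ and $v$. Let $\beta=\gamma/(Ke^K)$. Call $uv$ \emph{near} if
$\nu(u,v)>\beta k^2$, and \emph{far} otherwise. Since $\sum_v\nu(u,v)\le k^3$, each
vertex is in at most $k/\beta$ near pairs. Define the events
\begin{align*}
\mathcal L(u,v)&:\quad u\in L\text{ and }X(w)>X(u)\text{ for all }w\in N[v],\\
\mathcal R(u,v)&:\quad u\in R\text{ and }Y(w)>Y(u)\text{ for all free }w\in N[v],
\end{align*}
and the random variable
\[
M(u,v)=\begin{cases}
e^{g_L(u)}\,\mathbf 1[\mathcal L(u,v)\text{ fails}]&\text{if $uv$ is near},\\
e^{g_L(u)+g_R(u)}\,\mathbf 1[\mathcal L(u,v)\text{ and }\mathcal R(u,v)
\text{ both fail}]&\text{if $uv$ is far}.
\end{cases}
\]

\begin{lem}\label{lem:round}
Each of $\mathcal L(u,v)$ and $\mathcal R(u,v)$ implies that the non-edge $uv$ is
separated. Moreover, $\pe{M(u,v)}\le1$.
\end{lem}
\begin{proof}
The sets $L$ and $R$ are disjoint, and no edge joins them. So if $u\in L$, then
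$z(u)$ is the right endpoint of $I(u)$. Under $\mathcal L(u,v)$ we have $z(w)>z(u)$
for all $w\in N[v]$, so $I(v)$ lies to the right of $I(u)$. The argument for
$\mathcal R(u,v)$ is the mirror image.

If $u\notin L\cup R$, then $M(u,v)=1$. Given $X(u)=x\le K$, the event
$\mathcal L(u,v)$ has probability at least $e^{-x}$, and $g_R(u)=0$. So the
conditional mean of $M(u,v)$ is at most $(1-e^{-x})e^{g(x)}\le1$.

It remains to condition on $u$ being free and $Y(u)=y\le K$. Then $g_L(u)=0$, so
$M(u,v)=1$ if $uv$ is near. Suppose $uv$ is far. If we also fix all the labels $X$,
the probability of $\mathcal R(u,v)$ is
\[
\exp\Big(-\frac yk\sum_{w\in N[v]}\frac{\mathbf 1[w\text{ is free}]}{q_w}\Big).
\]
Furthermore,
\[
\frac{\pp{w\text{ is free}\mid u\text{ is free}}}{q_w}
=e^{K|N[w]\cap N[u]|/k}\le1+e^K\,\frac{|N[w]\cap N[u]|}{k}.
\]
Averaging over the labels $X$ with Jensen's inequality, $\mathcal R(u,v)$ has
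conditional probability at least $\exp(-y-ye^K\nu(u,v)/k^2)\ge e^{-y-\gamma}$. So the
conditional mean of $M(u,v)$ is at most $(1-e^{-y-\gamma})e^{g(y)}=1$.
\end{proof}

Call $v$ \emph{active} if $X(v)\le K$ or $Y(v)\le K$. Vertices are active
independently, each with probability $O(1/k)$.

\begin{lem}\label{lem:product}
Let $h$ and $C$ be constants, and let $u_1,\dots,u_h$ be distinct vertices. Let
$M_1,\dots,M_h$ be random variables with values in $[0,C]$, determined by one
invocation, such that $M_j=1$ unless $u_j$ is active. Then
\[
\pe{M_1\cdots M_h}\le\exp\Big(\sum_j(\pe{M_j}-1)+O(k^{-2})\Big).
\]
\end{lem}
\begin{proof}
Expand $\prod_j(1+(M_j-1))$. A term with two or more factors $M_j-1$ is bounded, and
vanishes unless two specified vertices are active. So its mean is $O(k^{-2})$. Now
use $1+x\le e^x$.
\end{proof}

\begin{thm}\label{thm:n}
Let $G$ have $n>\Delta$ vertices and maximum degree at most $\Delta$. Suppose that
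$n\ge\Delta^2$, or that every two vertices have $o(\Delta)$ common neighbors. Then
\[
\boxi(G)\le\Big(\frac{3}{2\pi^2}+o(1)\Big)\Delta\ln n.
\]
\end{thm}
\begin{proof}
For $n\ge\Delta^8$ this follows from Theorem~\ref{thm:deg}, so assume $n<\Delta^8$.
Let
\[
W=\frac{1+\eps}{4}\ln n,\qquad t=\left\lceil\frac{Wk}{(1-3\eps)\zeta}\right\rceil,
\qquad h=\left\lceil\max\Big\{\frac8{\eps\theta},\frac4\eps\Big\}\right\rceil.
\]
Then $t=o(k^2)$ and $h$ is a constant. Invoke \textbf{TWO-ENDS} independently $t$
times. Call a vertex \emph{weak} if the sum of its left scores or the sum of its right
scores is below $W$. Let $F$ be the graph formed by the non-edges of $G$ that have no
weak end and are never separated. We show that the weak vertices and $F$ are cheap to
repair.

\smallskip\noindent\emph{Weak vertices.}
Apply \eqref{eq:score} with $\mu=k$ and with $\mu=kq_u$. Since $u$ is free with
probability $q_u$, independently of $Y(u)$, both $e^{-\theta g_L(u)}$ and
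$e^{-\theta g_R(u)}$ have mean at most $1-(1-2\eps)\theta\zeta/k$. Take $h$ distinct
vertices, and choose left or right for each. By Lemma~\ref{lem:product} and Markov's
inequality, all $h$ chosen sums are below $W$ with probability at most
\[
\exp\big(h\theta W-ht(1-2\eps)\theta\zeta/k+o(1)\big)
\le(1+o(1))e^{-\eps\theta Wh}=O(n^{-2}).
\]
So for each vertex $b$, the expected number of $h$-sets of weak vertices in $N[b]$ is
$O(k^hn^{-2})$. If $N[b]$ contains at least $\eps k$ weak vertices, there are
$\Omega(k^h)$ such sets. This therefore has probability $O(n^{-2})$.

\smallskip\noindent\emph{The graph $F$.}
Put $\omega(uv)=e^{-2W}$ for near pairs and $\omega(uv)=e^{-4W}$ for far pairs. Let
$u_1v_1,\dots,u_hv_h$ be vertex-disjoint non-edges. Multiply the values of
$\prod_jM(u_j,v_j)M(v_j,u_j)$ over the $t$ invocations. By Lemmas~\ref{lem:round}
and~\ref{lem:product}, the result has mean at most $1+o(1)$. If all $h$ pairs belong
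to $F$, it is at least $\prod_j\omega(u_jv_j)^{-1}$. Hence
\[
\pp{u_1v_1,\dots,u_hv_h\in E(F)}\le(1+o(1))\prod_j\omega(u_jv_j).
\]
For a fixed $u$, the far pairs contribute at most $n^{-\eps}$ to $\sum_v\omega(uv)$.
If $n\ge\Delta^2$, the near pairs contribute at most
$(k/\beta)n^{-(1+\eps)/2}=O(n^{-\eps/2})$. Under the other hypothesis
$\nu(u,v)=o(k^2)$ for all non-edges, and there are no near pairs.

So the expected number of $h$-edge matchings of $F$ whose edges all meet $N[b]$ is
$O(k^hn^{-\eps h/2})=O(k^hn^{-2})$. As before, the probability that $F$ has at least
$\eps k$ disjoint edges meeting $N[b]$ is $O(n^{-2})$.

\smallskip\noindent\emph{The repair.}
With probability $1-O(1/n)$, neither event occurs for any $b$. Let $U$ consist of the
weak vertices and the vertices of a maximal matching of $F$. Every non-edge not yet
separated has an end in $U$, and $|N[b]\cap U|\le3\eps k$ for all $b$. By
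Lemmas~\ref{lem:basic}(b) and~\ref{lem:repair},
\[
\boxi(G)\le t+192\,\eps k\ln k\le(1+O(\eps))\frac{\Delta\ln n}{4\zeta}.\qedhere
\]
\end{proof}

Adding isolated vertices cannot decrease the boxicity, so we get the following.

\begin{cor}\label{cor:n}
Every graph with $n$ vertices and maximum degree $\Delta$ satisfies
\[
\boxi(G)\le\Big(\frac{3}{2\pi^2}+o(1)\Big)\Delta\ln\max\{n,\Delta^2\}
\le\Big(\frac{3}{\pi^2}+o(1)\Big)\Delta\ln n.
\]
\end{cor}

\section{Tight examples}

Like Erd\H{o}s, Kierstead and Trotter \cite{EKT}, we take a random bipartite graph and
apply a union bound over short initial segments of the orders. Two other ingredients
have precedents. Bir\'o et al.\ \cite{Biro} used Talagrand's inequality, and the Euler
product $\prod_j(1-q^j)$ which underlies $\phi$, for dense random posets. Counting
disjoint configurations in order to get concentration is an idea of Bollob\'as
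\cite{Bol}.

Let $H$ have sides $A,B$ of size $m$, with each pair joined independently with
probability $p=D/m$, where $D\to\infty$. We treat two cases together.
\begin{align*}
\textit{Case 1:}&\quad D\ln^2D\le m\le D^2,
&t&=\Big\lfloor(1-\eps)^3\,\frac{D\ln m}{2\zeta}\Big\rfloor.\\
\textit{Case 2:}&\quad m=\ell^2\text{ with }\ell=\lceil\exp(\ln^3D)\rceil,
&t&=\Big\lfloor(1-\eps)^4\,\frac{2D\ln D}{\zeta}\Big\rfloor.
\end{align*}
The aim is to show that $f(H)>t$ with high probability. In Case 2 there are so many
vertices that many pairs $a,a'$ occupy similar positions in all $t$ orders. If $b$ is
adjacent to $a'$, only the orders with $a$ before $a'$ can separate $ab$. For one
vertex of the pair, these carry at most about half of its weight. This accounts for
the factor $2$ in $2/\zeta$.

Let $s=\lceil3\ln m/p\rceil$ and $r=\lceil\ln^3m\rceil$. In both cases
\[
p\le\tfrac12,\qquad s\le m,\qquad r=D^{o(1)},\qquad t=o(m),\qquad ts=O(m\ln^2m).
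\]
Define $(\rho,\kappa)=(m^{-(1-\eps)/2},\,rs)$ in Case 1, and
$(\rho,\kappa)=(D^\eps/(6\ell),\,\ell r^2)$ in Case 2. Using $D\le m\le D^2$ in Case
1, we have in both cases
\begin{equation}\label{eq:rho}
\min\{\rho^2,\ \rho/\kappa\}\ \ge\ D^{\eps/2-o(1)}/m.
\end{equation}

\begin{defn}[Lists and blocking]
A \emph{list} on $A$ consists of $t$ sequences, each of $s$ distinct vertices of $A$.
A set $S\subseteq A$ \emph{blocks} $a$ if, in every sequence containing $a$, some
vertex of $S$ precedes $a$. The same terms apply to $B$.
\end{defn}

\begin{lem}\label{lem:oneside}
For every list on $A$ there are a set $A'\subseteq A$ with $|A'|\ge\eps^2m/(40r)$, and
sets $\Phi(S)\subseteq A'$ for all $S\subseteq A\setminus A'$, with the following
properties.
\begin{enumerate}
\item[(a)] Each $a\in\Phi(S)$ is blocked by a set $\Gamma(a,S)\subseteq S$ of size at
most $r$. For fixed $S$, no vertex lies in more than $\kappa$ of these sets.
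\item[(b)] If $S$ contains each vertex of $A\setminus A'$ independently with
probability $p$, then $\pp{a\in\Phi(S)}\ge\rho$ for every $a\in A'$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: weights.}
Delete from the sequences all vertices that occur more than $r$ times. There are at
most $ts/r=o(m)$ of these. Let $A_0$ consist of the vertices of $A$ that are neither
deleted nor first in a shortened sequence. Then $|A_0|=m-o(m)$.

If $a\in A_0$ lies in the $i$th shortened sequence, let $T_i(a)$ be the set of its
predecessors there. A set meeting all these $T_i(a)$ blocks $a$ in the original list.
Each $a$ has at most $r$ sets $T_i(a)$, and each vertex lies in $T_i(a)$ for at most
$rs$ pairs $(i,a)$.

Let $\lambda=(1-\eps)p$. Put $w_i(a)=\phi(\lambda|T_i(a)|)$ if $a$ lies in the $i$th
sequence, and $w_i(a)=0$ otherwise. For fixed $i$, the sizes $|T_i(a)|$ are distinct
positive integers. So every nondecreasing $\psi$ with $\psi(0)=0$ satisfies
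\begin{equation}\label{eq:total}
\sum_{a\in A_0}\sum_i\psi(w_i(a))\le\frac t\lambda\int_0^\infty\psi(\phi(x))\,dx.
\end{equation}

\smallskip\noindent\emph{Step 2: vertices that are easy to block.}
In Case 1 take $\psi(y)=y$. The right side of \eqref{eq:total} is at most
$\frac12(1-\eps)^2m\ln m$. So the set $A_1$ of vertices $a\in A_0$ with
$\sum_iw_i(a)\le\frac12(1-\eps)\ln m$ has size at least $\eps m/2$.

In Case 2 choose $\tau=\tau(\eps)>0$ with
$\int_0^\infty\min\{\tau,\phi\}\le\eps\zeta/2$, and take
$\psi(y)=y/2+\min\{\tau,y\}$. The right side of \eqref{eq:total} is at most
$(1-\eps)^2m\ln D$. So at least $\eps m/2$ vertices $a\in A_0$ satisfy
\begin{equation}\label{eq:load}
\sum_i\psi(w_i(a))\le(1-\eps)\ln D.
\end{equation}
The \emph{type} of such a vertex is the vector with entries
$n_i=\lfloor w_i(a)/\tau\rfloor$. Since $\sum_in_i\le2\ln D/\tau$, the number of types
is at most $(t+1)^{2\ln D/\tau}=\exp(O(\ln^2D))=o(\ell)$. Cut the vertices of each type
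into \emph{groups} of size $\ell$, leaving fewer than $\ell$ over. In total $o(m)$
vertices are left over, so the groups cover at least $\eps m/3$ vertices.

For distinct $a,a'$ in one group, let $J(a,a')$ be the set of $i$ such that $a$ lies in
the $i$th sequence and $a'\notin T_i(a)$. Call $a'$ a \emph{partner} of $a$ if
\[
\sum_{i\in J(a,a')}w_i(a)\le(1-\eps)\ln D.
\]
We claim that one of $a,a'$ is a partner of the other. If $n_i>0$, both lie in the
$i$th sequence, so $i$ belongs to exactly one of $J(a,a')$ and $J(a',a)$. By symmetry
we may assume $\sum_{i\in J(a,a')}n_i\le\frac12\sum_in_i$. Since
$\tau n_i\le w_i(a)\le\tau n_i+\min\{\tau,w_i(a)\}$,
\[
\sum_{i\in J(a,a')}w_i(a)\le\frac12\sum_i\tau n_i+\sum_i\min\{\tau,w_i(a)\}
\le\sum_i\psi(w_i(a)).
\]
The claim now follows from \eqref{eq:load}.

Thus among any $j$ vertices of a group, one has at least $(j-1)/2$ partners. So at most
$\ell/2+1$ vertices of a group have fewer than $\ell/4$ partners. Let $A_1$ be the set
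of vertices with at least $\ell/4$ partners. Then $|A_1|\ge\eps m/9$.

\smallskip\noindent\emph{Step 3: the set $A'$.}
Associate with $a\in A_1$ the sets $T_i(a)$ and, in Case 2, its set of partners. These
are at most $r+1$ sets, and none contains $a$. Select each vertex of $A_1$
independently with probability $\eps/(2r+2)$. By Markov's inequality, with probability
at least $1/2$ no set associated with $a$ has more than an $\eps$ fraction of its
vertices selected. This event is independent of the selection of $a$. Let $A'$ consist
of the selected vertices for which it holds. For some outcome,
$|A'|\ge\eps|A_1|/(4r+4)\ge\eps^2m/(40r)$. Fix this $A'$. For $a\in A'$ and $S$ as in
(b),
\begin{equation}\label{eq:hit}
\pp{S\cap T_i(a)\ne\emptyset}\ge1-e^{-\lambda|T_i(a)|}=e^{-w_i(a)}.
\end{equation}

\smallskip\noindent\emph{Step 4: the sets $\Phi(S)$.}
Whenever $S$ meets every $T_i(a)$, form $\Gamma(a,S)$ by taking one vertex from each
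$S\cap T_i(a)$. In Case 1, let $\Phi(S)$ be the set of all such $a\in A'$. Then (a)
holds by Step 1. By \eqref{eq:hit} and Harris's inequality,
$\pp{a\in\Phi(S)}\ge\exp(-\sum_iw_i(a))\ge\rho$.

In Case 2, let $\Phi_0(S)$ be the set of $a\in A'$ such that $S$ meets every $T_i(a)$
and contains a partner of $a$. Each $a\in A'$ has between $\ell/5$ and $\ell$ partners
$a'\notin A'$. For each of them, consider the event that $a'\in S$ and that $S$ meets
$T_i(a)$ for all $i\in J(a,a')$. This event implies $a\in\Phi_0(S)$. By
\eqref{eq:hit} and Harris's inequality, its probability is at least $pD^{\eps-1}$. Two
such events occur together with probability at most $p^2$. By inclusion--exclusion,
\[
\pp{a\in\Phi_0(S)}\ge\frac\ell5\,pD^{\eps-1}-(\ell p)^2
=\frac{D^\eps}{5\ell}-\frac{D^2}{\ell^2}.
\]

For $x\in A$, let $U(x)$ be the set of $a\in A'$ with $x\in T_i(a)$ for some $i$. Then
$|U(x)|\le rs$. Let $Q(y)$ be the group of $y$, or $\emptyset$ if $y$ has no group.
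The group of each member of $\Phi_0(S)$ meets $S$, so
\[
\frac{|U(x)\cap\Phi_0(S)|}{\ell}\le\sum_{y\in S}\frac{|U(x)\cap Q(y)|}{\ell}.
\]
The right side is a sum of independent $[0,1]$-valued variables, with mean at most
$prs\le r^2/2$. It exceeds $r^2$ with probability at most $e^{-r^2/6}\le m^{-2}$. Put
$\Phi(S)=\Phi_0(S)$ if $|U(x)\cap\Phi_0(S)|\le\kappa$ for all $x$, and
$\Phi(S)=\emptyset$ otherwise. Then (a) holds, and
\[
\pp{a\in\Phi(S)}\ge\frac{D^\eps}{5\ell}-\frac{D^2}{\ell^2}-\frac1m\ge\rho.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:twosides}
Fix a list on $A$ and a list on $B$. With probability at least $1-\exp(-mD^{\eps/3})$,
there is a non-edge $ab$ of $H$ such that $N(b)$ blocks $a$ and $N(a)$ blocks $b$.
\end{lem}
\begin{proof}
A \emph{certificate} is a subset of $A\times B$ consisting of a non-edge $ab$, at most
$r$ edges from $b$ to a set that blocks $a$, and at most $r$ edges from $a$ to a set
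that blocks $b$. Let $Z$ be the largest number of pairwise disjoint certificates. We
need to bound $\pp{Z=0}$, and we begin with $\pe{Z}$.

Apply Lemma~\ref{lem:oneside} to both lists, obtaining $A',\Phi_A$ and $B',\Phi_B$. For
$a\in A'$ and $b\in B'$, consider the three events
\[
a\in\Phi_A(N(b)\setminus A'),\qquad b\in\Phi_B(N(a)\setminus B'),\qquad ab\notin E(H).
\]
Let $\xi=\min\{1/2,\,1/(4r\kappa\rho)\}$. Intersect each event with the success of its
own independent coin, biased so that the resulting events $E^1_{ab},E^2_{ab},E^3_{ab}$
have probabilities exactly $\rho,\rho,\xi$. Apart from the coins, the three families
depend on the disjoint sets of pairs $(A\setminus A')\times B'$,
$A'\times(B\setminus B')$ and $A'\times B'$. So the three families are independent.

Call $ab$ \emph{marked} if all three events hold. The expected number of marked pairs
is $|A'||B'|\rho^2\xi$, and the sets $\Gamma$ give each marked pair a certificate. Two
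of these certificates can meet in only two ways. Either the pairs are $ab$ and $a'b$,
and $\Gamma(a,N(b)\setminus A')$ meets $\Gamma(a',N(b)\setminus A')$, or the same holds
with the sides exchanged.

Condition on the edges and coins that determine the events $E^1$. If $E^1_{ab}$ holds,
Lemma~\ref{lem:oneside}(a) leaves at most $r\kappa$ choices of $a'\ne a$ for an
intersection of the first kind. For each choice, the events
$E^2_{ab},E^2_{a'b},E^3_{ab},E^3_{a'b}$ are independent, so all hold with probability
$\rho^2\xi^2$. The second kind is symmetric. Hence the expected number of intersecting
pairs of these certificates is at most
\[
2|A'||B'|\,\rho\cdot r\kappa\cdot\rho^2\xi^2\le\tfrac12|A'||B'|\rho^2\xi.
\]
Discard one certificate from each intersecting pair. By \eqref{eq:rho},
\[
\pe{Z}\ge\tfrac12|A'||B'|\rho^2\xi\ge mD^{\eps/2-o(1)}.
\]

Let $j=\lceil\pe{Z}/2\rceil$. Since $Z\le m^2$, we have $\pp{Z\ge j}\ge m^{-2}$. The
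variable $Z$ depends on $H$ alone. Changing one pair changes it by at most $1$, and
each certificate consists of at most $2r+1$ pairs. Talagrand's inequality gives
\[
\pp{Z=0}\le m^2\exp\Big(-\frac{j}{4(2r+1)}\Big)\le\exp(-mD^{\eps/3}).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:lower}
In both cases, $f(H)>t$ with probability $1-o(1)$.
\end{lem}
\begin{proof}
There are at most $m^{2ts}=\exp(mD^{o(1)})$ pairs of lists. So with probability
$1-o(1)$, the conclusion of Lemma~\ref{lem:twosides} holds for all of them. Also, with
probability at least $1-m^{2s}e^{-ps^2}\ge1-m^{-s}$, there is an edge between every
$s$-subset of $A$ and every $s$-subset of $B$. Assume both properties.

Suppose that $t$ orders of $A$ separate all non-edges. Their initial segments of
length $s$ form a list on $A$, and those of the dual orders form a list on $B$. Take a
non-edge $ab$ as in Lemma~\ref{lem:twosides}, and an order $\sigma$ that separates it.
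No neighbor of $b$ precedes $a$ in $\sigma$, although $N(b)$ blocks $a$. So $a$ is not
among the first $s$ vertices of $\sigma$. Likewise, no neighbor of $a$ precedes $b$ in
the dual order, so $b$ is not among its first $s$ vertices.

Now let $a'$ and $b'$ be any vertices of these two initial segments. Then
$\sigma(a')<\sigma(a)<\sigma^*(b)\le\sigma^*(b')$, so $a'b'$ is a non-edge. Thus no
edge joins the two segments, a contradiction.
\end{proof}

\begin{thm}\label{thm:tight}
As $\Delta\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] The largest dimension of a poset of maximum degree at most $\Delta$ is
$(12/\pi^2+o(1))\Delta\ln\Delta$.
\item[(b)] The largest boxicity of a bipartite graph of maximum degree at most
$\Delta$ is $(6/\pi^2+o(1))\Delta\ln\Delta$.
\item[(c)] If $2\Delta\ln^2\Delta\le n\le\Delta^2$, some graph with $n$ vertices and
maximum degree at most $\Delta$ has boxicity at least
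$(3/(2\pi^2)-o(1))\Delta\ln n$. In particular, for $n=\Delta^2$ the largest boxicity of
such a graph is $(3/(2\pi^2)+o(1))\Delta\ln n$.
\end{enumerate}
\end{thm}
\begin{proof}
The upper bounds are Theorems~\ref{thm:deg} and~\ref{thm:n}. For the lower bounds, let
$D=\lfloor(1-\eps)\Delta\rfloor$. In both cases, $H$ has a vertex of degree above
$\Delta$ with probability at most $2me^{-\eps^2D/3}=o(1)$. By Lemmas~\ref{lem:lower}
and~\ref{lem:basic}(d), some $H$ of maximum degree at most $\Delta$ has $\dim(P_H)>t$
and $\boxi(H)>t/2$. Case 2 gives (a) and (b). For (c), use Case 1 with
$m=\lfloor n/2\rfloor$, and add an isolated vertex if $n$ is odd.
\end{proof}

\subsection{Boxicity of Random Bipartite Graphs}

In Case 1 the upper and lower bounds agree for almost every $H$. The order of
magnitude of $\dim(P_H)$ in this range was known from \cite{FK,EKT}.

\begin{cor}\label{cor:random}
Let $D\to\infty$ and $D\ln^2D\le m\le D^2$. Let $H$ be the random bipartite graph with
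sides of size $m$ and edge probability $D/m$. With probability $1-o(1)$,
\[
\boxi(H)=\Big(\frac{3}{2\pi^2}+o(1)\Big)D\ln m
\qquad\text{and}\qquad
\dim(P_H)=\Big(\frac{3}{\pi^2}+o(1)\Big)D\ln m.
\]
\end{cor}
\begin{proof}
The lower bounds follow from Lemmas~\ref{lem:lower} and~\ref{lem:basic}(d). By the
Chernoff bound, with probability $1-o(1)$ all degrees are at most $(1+o(1))D$, and no
two vertices have more than $2D/\ln^2D$ common neighbors. So Theorem~\ref{thm:n} gives
the upper bound on $\boxi(H)$. Finally, the dimension of a poset that is not a chain
is at most twice the boxicity of its comparability graph \cite{ABC}.
\end{proof}

\end{document}
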